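\documentclass[a4paper,10pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{rem}{Remark}[section]
\newenvironment{proof}{\noindent\emph{Proof.}}{\hfill$\square$\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}

\title{Hearing the Shape of a Nonlinear Drum by Harmonic Backpropagation with One Source and One Microphone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
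\maketitle

\begin{abstract}
The recovery of a vibrating body from one scalar input and one scalar output is studied. The body is pushed by a force with a fixed spatial profile and an adjustable time signal, and it is heard at a single point. It is assumed to have a quadratic nonlinearity where it is pushed. It is shown that the harmonics generated there act as an infinite family of secondary sources, which can be separated without any knowledge of the body. It is proved that the response determines every bounded Lipschitz domain in dimension two or three up to a rigid motion, whatever the nonnegative smooth profile and wherever the microphone is placed. This version of Kac's question has a negative answer for linear membranes. Moreover, for a generic profile the response determines an arbitrary compact Riemannian manifold. The statement about arbitrary profiles is false in dimension sixteen.
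\end{abstract}

\bigskip
\noindent{\footnotesize Mathematics Subject Classification (MSC2020): 35R30, 35L71, 58J53}

\section{Introduction}

A membrane whose restoring force is not proportional to its displacement returns more frequencies than it receives. If the force contains a quadratic term, a vibration $u_\omega$ at frequency $\omega$ feeds a second one at frequency $2\omega$. Schematically,
\begin{equation}
(\Delta+4\omega^2)u_{2\omega}\sim-\chi\,u_\omega^2,
\end{equation}
where $\chi$ is the strength of the nonlinearity. Ammari, Garnier and Millien \cite{AGM} used this effect to locate a small nonlinear reflector in a random medium. At the fundamental frequency the reflector competes with everything around it. At the doubled frequency it is the only emitter, and it can be imaged however weak it is. We take the following setting from their work: a nonlinear spot is a secondary source, whose emission carries information that the linear response of an unknown medium does not. Our functional in section \ref{sec4} resembles their backpropagation functional. Here the spot will serve as the probe, and the medium will be the object to be found.

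Kac \cite{Kac} asked whether the sound of a drum determines its shape. Positive answers are known in special classes of domains, see for instance \cite{Zelditch,HZ}, but the eigenvalues do not suffice in general \cite{GWW}. One may then give the listener more, by letting him drive the drum at one place with any signal and record the response. This does not suffice either: Buser, Conway, Doyle and Semmler \cite{BCDS} found two different drums which sound the same at well-chosen points. The related question of hearing where a known drum is struck is studied in \cite{WX}. All these results concern the linear equation.

Since the work of Kurylev, Lassas and Uhlmann \cite{KLU}, it is known that nonlinear interactions can compensate for missing data. Sources and receivers may lie in disjoint open sets \cite{FLO}. Tzou \cite{Tzou} reduced the receivers to a single point, and this was extended to Lorentzian manifolds in \cite{NOT}. These are the closest results to ours. In all of them the source ranges over the functions supported in an open set, so that infinitely many independent actuators are needed. The single-measurement results \cite{HLO,KLOU} combine infinitely many spatial profiles into one source and observe on an open set. This leaves open whether the source can also be reduced to one channel. That is the driven form of Kac's question for a nonlinear membrane, and we know of no earlier result on it.

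More precisely, we consider the wave equation with a quadratic term and a force $f(t)b(x)$. The profile $b\ge0$ is fixed, unknown, and may have arbitrarily small support. One records a single function of time. We prove that the map from $f$ to this recording determines the shape of every drum in $\R^2$ and of every room in $\R^3$ (Theorem \ref{thmA}). No convexity, analyticity or genericity is assumed. For profiles satisfying an explicit generic condition, the same map determines any compact Riemannian manifold, together with the source and the microphone (Theorem \ref{thmB}). Some restriction is needed in higher dimension, since we exhibit two different domains of $\R^{16}$ with the same nonlinear response.

Several tools are borrowed. Differentiating a backpropagation functional in time produces Lie brackets, as for the switching functions and observation spaces of control theory \cite{AS,HK}. Agrachev and Sarychev \cite{ASar} showed how a quadratic term creates new control directions. Algebras of functions stable under the Laplacian are studied in \cite{MR}, and we compare two of them by Cartan's method of equivalence \cite{Olver}. The last step for manifolds is the boundary control method \cite{BK}, and the example uses the Clifford systems of \cite{FKM}. The main new step is the proof that one source generates all the invariants obtained from the fundamental mode by products and Laplacians.

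Section \ref{sec2} describes the model and the data. The secondary sources are constructed in section \ref{sec3}. In section \ref{sec4} we show that their backpropagation functionals are determined by the data. The main results are stated and proved in section \ref{sec5}, and their hypotheses are tested on examples in section \ref{sec6}. Three technical proofs are placed in appendices.

\section{Problem formulation}\label{sec2}

Let $n\ge2$. Let $M$ be a bounded connected open subset of $\R^n$, or the interior of a smooth compact connected Riemannian manifold with or without boundary. Let $A$ be the self-adjoint realization of $-\Delta$ with form domain $H^1_0(M)$. We denote by $E_\lambda$ the orthogonal projection onto $\ker(A-\lambda)$, which is zero if $\lambda$ is not an eigenvalue. All functions are real. The displacement $u=u^f$ solves
\begin{equation}\label{wave}
\left\{
\begin{aligned}
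&\partial_t^2u+Au=\chi(x)u^2+f(t)\,b(x),\qquad t>0,\\
&u|_{t=0}=\partial_tu|_{t=0}=0,
\end{aligned}\right.
\end{equation}
and the microphone records
\begin{equation}
\Lambda f(t)=\int_M u^f(t,x)\,d\nu(x).
\end{equation}
We call $(M,\chi,b,\nu)$ an \emph{instrument} if the following assumptions hold.
\begin{itemize}
\item The profile $b\in C_c^\infty(M)$ is nonnegative and not identically zero.
\item The coefficient $\chi\in C^\infty(M)$ equals $1$ near $\supp b$. Either $\chi$ has compact support, or $n\le3$ and $\chi,\nabla\chi$ are bounded.
\item The microphone $\nu$ is a nonzero finite positive measure with compact support in $M$. The main example is a Dirac mass.
\end{itemize}
Both the homogeneous nonlinear drum $\chi\equiv1$ and a linear drum with one small nonlinear patch are covered. Any other positive constant value of $\chi$ near $\supp b$ is reduced to $1$ by rescaling $u$, $b$ and $\nu$.

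Put $\cH^k=D((1+A)^{k/2})$. Take $s=2$ if $n\le3$ and $s=n$ otherwise, so that the elements of $\cH^s$ are continuous in $M$. The state is $z=(u,v)$, where $v=\partial_tu$. It belongs to $\cE=\cH^s\times\cH^{s-1}$, on which $\cL(u,v)=(v,-Au)$ generates a group. Given $T>0$, an \emph{input} is a function $f\in C_c^\infty(0,T)$, and \emph{small} refers to its $L^1$ norm. The next statement is proved in Appendix \ref{appA}.

\begin{proposition}\label{wellposed}
Let $T>0$.
\begin{itemize}
\item[(i)] For $f$ in a ball around $0$ in $L^1(0,T)$, problem \eqref{wave} has a unique solution $z^f\in C([0,T];\cE)$, which depends analytically on $f$. The time-$T$ flow of the unforced equation is analytic near $0\in\cE$.
\item[(ii)] If $f$ is an input, then $u^{\varepsilon f}(t,x)$ is smooth in $(\varepsilon,t,x)$ for $0\le t<T$ and $x\in M$, as long as $\varepsilon f$ is in this ball.
\item[(iii)] Let $f$ be an input in this ball, $0<t<T$, $\eta\in C_c^\infty(-1,1)$, and $f_\varepsilon=f+\eta((\cdot-t)/\varepsilon)$. Then $z^{f_\varepsilon}(t)\to z^f(t)$ in $C^\infty_{\rm loc}(M)$ as $\varepsilon\to0$.
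\end{itemize}
\end{proposition}

Two instruments $(M_j,\chi_j,b_j,\nu_j)$, $j=1,2$, \emph{sound the same} if, for every $T>0$, one has $\Lambda_1f=\Lambda_2f$ on $[0,T]$ for all sufficiently small inputs. The problem is to decide whether this forces $M_1$ and $M_2$ to be isometric. None of the four components of an instrument is assumed to be known.

\section{Secondary sources}\label{sec3}

We treat two instruments at once. In this section and the next, $M$ stands for the disjoint union of $M_1$ and $M_2$. A function on $M$ is a pair $a=(a_1,a_2)$, and we write
$$
[W]=\Big(\int_{M_1}W,\ \int_{M_2}W\Big),\qquad U_j=\{b_j>0\},\qquad U=U_1\sqcup U_2 .
$$
A pair of numbers is \emph{matched} if its two entries are equal. The computations of this section are algebraic and do not use the data.

\subsection{Local functionals}

A \emph{local functional} is an expression $K=[W]$, where $W$ is a polynomial in $u$, $v$ and their spatial derivatives, with smooth compactly supported coefficients. Denote by $K_u$ and $K_v$ its variational derivatives, and set
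\begin{equation}
\{K,L\}=[K_uL_v-K_vL_u],\qquad X_K=(K_v,-K_u).
\end{equation}
This is the usual Poisson bracket. It satisfies the Jacobi identity, and
\begin{equation}\label{commutator}
X_{\{K,L\}}=DX_K\,X_L-DX_L\,X_K .
\end{equation}
Choose $\kappa\in C_c^\infty(M)$ equal to $1$ near $\supp b$, and put
$$
\sH=\Big[\kappa\Big(\frac{v^2}2+\frac{|\nabla u|^2}2-\frac{u^3}3\Big)\Big],\qquad \sQ=[bu].
$$
Near $\supp b$, equation \eqref{wave} reads $\partial_tz=X_{\sH}(z)-fX_{\sQ}$. If the coefficients of $K$ are supported in $\supp b$, then
\begin{equation}\label{dot}
\{K,\sH\}=[K_uv+K_v(\Delta u+u^2)].
\end{equation}

Let $\g$ be the smallest linear space which contains $\sQ$ and all pairs of constants, and which is stable under $\{\cdot,\sH\}$ and $\{\cdot,\sQ\}$. For $K\in\g$ the field $X_K(z)$ is supported in $\supp b$. We call these fields the secondary sources.

The space $\g$ is closed under brackets. Indeed, by the Jacobi identity, the local functionals $L$ such that $\{\g,L\}\subset\g$ form a Lie algebra. This algebra contains $\sH$, $\sQ$ and the constants, hence it contains $\g$.

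We say that a differential polynomial $W$ is \emph{admissible} if $[b^mW]\in\g$ for all sufficiently large integers $m$.

\subsection{Second-harmonic sources}

For a smooth function $c$ supported in $\supp b$, consider
$$
K^0_c=[cu],\qquad K^1_c=[cv],\qquad K^2_c=[u\Delta c+cu^2],\qquad K^3_c=[(\Delta c+2cu)v].
$$
By \eqref{dot}, each of them is the bracket of the preceding one with $\sH$. Moreover,
\begin{equation}\label{shg}
\{K^2_c,K^1_b\}=[b\Delta c]+2K^0_{bc}.
\end{equation}
Since $K_b^0=\sQ$, induction shows that $K^i_{b^m}\in\g$ for $0\le i\le3$ and $m\ge1$.

\begin{rem}
For $c=b$, formula \eqref{shg} expresses second-harmonic generation. A force with profile $b$ and a high frequency produces a vibration whose leading term has profile $b$. Its square is a source with profile $b^2$, whatever the rest of the drum looks like.
\end{rem}

Next we remove the linear term from $K^3_c$. For two such functions $c$ and $d$, the terms containing $uv$ cancel in
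$$
\{K^3_c,K^3_d\}=2[(c\Delta d-d\Delta c)v].
$$
For $c=b$ and $d=b^{m-1}$ we have $c\Delta d-d\Delta c=\frac{m-2}m\Delta b^m$. Hence $[v\Delta b^m]\in\g$ for $m\ge3$. Subtracting it from $K^3_{b^m}$ gives
\begin{equation}\label{uv}
[b^muv]\in\g,\qquad m\ge3 .
\end{equation}

These functionals allow us to separate monomials, because for any smooth coefficient $c$,
\begin{equation}\label{weight}
\{[c\,u^kv^l],[b^juv]\}=(k-l)[b^jc\,u^kv^l].
\end{equation}
Suppose that $\sum_{i=1}^N[c_iu^{k_i}v^{l_i}]\in\g$, where the numbers $k_i-l_i$ are distinct and nonzero. Let $m\ge3N$ and $1\le q\le N$. Apply \eqref{weight} $q$ times, with exponents $j\ge3$ whose sum is $m$. We get
$$
\sum_{i=1}^N(k_i-l_i)^q\,[b^mc_iu^{k_i}v^{l_i}]\in\g .
$$
Inverting a Vandermonde matrix, we see that each $c_iu^{k_i}v^{l_i}$ is admissible.

We apply this to a functional built from $N_c=\{[cuv],\sH\}=[c(v^2+u\Delta u+u^3)]$. An integration by parts gives
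$$
\{N_c,[duv]\}-2N_{cd}=[-4cd\,v^2+cd\,u^3-(\nabla c\cdot\nabla d)\,u^2].
$$
For $c=d=b^3$ the left-hand side belongs to $\g$, by \eqref{uv}. Therefore $v^2$ and $u^3$ are admissible.

For ordinary polynomials $p,q$ in $(u,v)$ one has $\{[b^mp],[b^{m'}q]\}=[b^{m+m'}(p_uq_v-p_vq_u)]$. Thus the admissible polynomials are stable under the bracket $p_uq_v-p_vq_u$. The bracket of $u^3$ and $v^2$ gives $u^2v$. Starting from $u$, brackets with $u^2v$ give all powers of $u$, and brackets with $v^2$ then give all monomials. Finally, by \eqref{dot},
$$
\{[b^mv^{l+1}],\sH\}=(l+1)[b^mv^l(\Delta u+u^2)].
$$
We have proved the following result.

\begin{proposition}\label{monomials}
For all $k,l\ge0$, the expressions $u^kv^l$ and $v^l\Delta u$ are admissible.
\end{proposition}

\subsection{Higher-order sources}

Call \emph{gradient} an expression $K_u$, where $K\in\g$ does not depend on $v$ and is homogeneous in $u$, of the same degree on $M_1$ and $M_2$. For example, $b$ is a gradient, and so is $b^mu$ for large $m$. Let $\cP$ be the algebra generated by $1$ and the gradients. It is graded by the degree in $u$. Its part $\cP_0$ of degree zero consists of functions on $M$.

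If $K$ and $W$ do not depend on $v$, then
$$
\{K,[b^mWv^{l+1}]\}=(l+1)[b^mK_uWv^l].
$$
So a factor $v$ can be exchanged for any gradient. Proposition \ref{monomials} and induction on the number of gradients yield the next statement.

\begin{proposition}\label{products}
For $W\in\cP$ and $k,l\ge0$, the expressions $Wu^kv^l$ and $Wv^l\Delta u$ are admissible.
\end{proposition}

We denote by $\cB(b)$ the smallest algebra of smooth functions on $M$ which contains $1$ and $b$ and is stable under $\Delta$. The algebras $\cB(\phi)$ and $\cB(b,\phi)$ are defined in the same way. They are also stable under
$$
\Gamma(a,a')=\nabla a\cdot\nabla a'=\tfrac12\big(\Delta(aa')-a\Delta a'-a'\Delta a\big).
$$

\begin{thm}\label{sources}
\begin{itemize}
\item[(i)] If $a\in\cB(b)$, then $b^ma\in\cP_0$ for all large $m$.
\item[(ii)] Let $\phi\in C^\infty(M)$ satisfy $\Delta\phi+\lambda\phi=0$, with the same constant $\lambda$ on $M_1$ and $M_2$. If $a\in\cB(b,\phi)$, then for all large $m$ there is $W\in\cP$ such that $b^ma=W(\phi)$.
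\end{itemize}
\end{thm}

\begin{proof}
Let $\cA=\cP_0$ in case (i), and $\cA=\{W(\phi):W\in\cP\}$ in case (ii). This is an algebra containing $1$ and $b$. We claim that
\begin{equation}\label{closure}
a\in\cA\quad\Longrightarrow\quad\Delta(b^ma)\in\cA\ \text{ for all large }m .
\end{equation}
In case (i), $\Delta(b^ma)$ is the gradient of $[b^ma\Delta u]$, which belongs to $\g$ by Proposition \ref{products}. In case (ii) we use the eigenvalue equation as a Lagrange multiplier. For homogeneous $W\in\cP$ and large $m$, the functional
$$
K=[b^mW(u)\,(\Delta u+\lambda u)]
$$
is homogeneous and belongs to $\g$. Its second factor vanishes at $u=\phi$, so only the variation of that factor contributes there:
$$
K_u(\phi)=(\Delta+\lambda)\big(b^mW(\phi)\big).
$$
This proves \eqref{closure}.

Let $\cA'$ be the set of $a\in C^\infty(M)$ such that $b^ma\in\cA$ for some $m$, and hence for all larger $m$. It is an algebra containing $\cA$. In case (ii) it contains $\phi$, since $b^mu$ is a gradient. For $a\in\cA'$ and $c=b^m$, we have
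$$
c^2\Delta a=2c\,\Delta(ca)-\Delta(c^2a)-a\,(2c\Delta c-\Delta c^2).
$$
If $m$ is large, \eqref{closure} shows that the right-hand side is in $\cA'$. Hence $\Delta a\in\cA'$, and the theorem follows.
\end{proof}

\section{Imaging functional}\label{sec4}

From now until the end of section \ref{sec5}, the two instruments are assumed to sound the same.

\subsection{Nonlinear backpropagation}

Fix $T>0$. For a small input $f$, let $S^f(t',t)$ be the propagator on $\cE$ of the linearized equation
$$
\partial_t\xi=\cL_t\xi,\qquad \cL_t(\xi_1,\xi_2)=\big(\xi_2,\,-A\xi_1+2\chi u^f(t)\xi_1\big).
$$
The last term is a bounded perturbation of $\cL$. Hence $S^f$ depends continuously, in operator norm, on $f\in L^1$.

An \emph{observable} $O$ is a pair of $C^1$ functions defined near the origins of $\cE_1$ and $\cE_2$. The basic one is $\ell(u,v)=\int u\,d\nu$. For $K\in\g$ and $0<t<T$, we define the backpropagation functional
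\begin{equation}\label{defJ}
J_K^f(t)=DO(z^f(T))\,S^f(T,t)\,X_K(z^f(t)).
\end{equation}
It pairs the secondary source $X_K$ with the measurement carried back from time $T$ to time $t$.

\begin{rem}
Take $O=\ell$ and $K=[cu^3]$. To leading order in $f$, \eqref{defJ} equals $-3\int c\,u^2w$, where $w=A^{-1/2}\sin((T-t)\sqrt A)\,\nu$ is the wave backpropagated from the microphone. This is a time-domain form of the second-harmonic functional of \cite{AGM}. Here $w$ travels in the unknown medium, so we have to prove that the data determine the functional.
\end{rem}

\begin{proposition}\label{backprop}
Suppose that $O(z^f(T))$ is matched for all small inputs $f$. Then $J_K^f(t)$ is matched for all $K\in\g$, all $0<t<T$ and all small inputs $f$.
\end{proposition}

\begin{proof}
The elements $K$ of $\g$ with the stated property form a linear space containing the constants. For any input $h$, Duhamel's formula gives
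$$
\frac d{d\varepsilon}O(z^{f+\varepsilon h}(T))\Big|_{\varepsilon=0}=-\int_0^Th(t)J^f_{\sQ}(t)\,dt .
$$
Hence this space contains $\sQ$.

Let $K$ have the property. By Proposition \ref{wellposed}(ii), $\xi(t)=X_K(z^f(t))$ is smooth in $(t,x)$, and it is supported in $\supp b$. Therefore
$$
\frac d{dt}S^f(T,t)\xi(t)=S^f(T,t)\big(\partial_t\xi-\cL_t\xi\big).
$$
We have $\partial_t\xi=DX_K(X_{\sH}-fX_{\sQ})$ and $\cL_t\xi=DX_{\sH}\,X_K$, while $DX_{\sQ}=0$. By \eqref{commutator},
\begin{equation}\label{switch}
\frac d{dt}J_K^f(t)=J^f_{\{K,\sH\}}(t)-f(t)\,J^f_{\{K,\sQ\}}(t).
\end{equation}
Thus the right-hand side is matched.

To separate its two terms, fix $t$ and replace $f$ by the input $f_\varepsilon$ of Proposition \ref{wellposed}(iii), with $\eta(0)=1$. Then $f_\varepsilon(t)=f(t)+1$ and $f_\varepsilon\to f$ in $L^1$. By parts (i) and (iii) of that proposition, the three factors in \eqref{defJ} converge. Consequently $J^f_{\{K,\sH\}}(t)-(f(t)+1)J^f_{\{K,\sQ\}}(t)$ is matched too. So $\{K,\sH\}$ and $\{K,\sQ\}$ both have the property, and the definition of $\g$ concludes the proof.
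\end{proof}

\subsection{The fundamental mode}

We apply Proposition \ref{backprop} with $O=\ell$ and arbitrary $T$. Let $c\in C_c^\infty(M)$. By the spectral theorem, the mean value of $\cos(\tau\sqrt\lambda)\cos(\tau\sqrt A)c$ over $0<\tau<L$ converges in $\cH^s$, as $L\to\infty$, to $\frac12E_\lambda c$ if $\lambda>0$ and to $E_0c$ if $\lambda=0$. Hence
\begin{equation}\label{average}
\int\cos(\tau\sqrt A)c\,d\nu\ \text{ matched for all }\tau>0
\quad\Longrightarrow\quad
\int E_\lambda c\,d\nu\ \text{ matched for all }\lambda\ge0 .
\end{equation}
The hypothesis of \eqref{average} holds whenever $K=[cv]\in\g$. Indeed, $X_K=(c,0)$, so that $J_K^0(t)=\int\cos((T-t)\sqrt A)c\,d\nu$.

The lowest eigenvalue of $A_j$ is simple, with a normalized eigenfunction $e_j>0$. The number $\int E_\lambda b_j\,d\nu_j$ is positive when $\lambda$ is this eigenvalue and zero for smaller $\lambda$. Taking $c=b$ in \eqref{average}, we find that both instruments have the same lowest eigenvalue $\lambda_*$. Put
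$$
\phi=E_{\lambda_*}b,\qquad \psi_j=\Big(\int e_j\,d\nu_j\Big)e_j .
$$
Both functions are positive in $M$, and $\int E_{\lambda_*}c\,d\nu=[c\psi]$.

\begin{proposition}\label{moments}
Let $\cB=\cB(b,\phi)$ if $\lambda_*>0$, and $\cB=\cB(b)$ if $\lambda_*=0$. For every $a\in\cB$, the pair $[\mathbf 1_Ua\psi]$ is matched.
\end{proposition}

\begin{proof}
We first show that $[b^ma\psi]$ is matched for large $m$. If $a\in\cB(b)$, then $[b^mav]\in\g$ by Theorem \ref{sources}(i) and Proposition \ref{products}, and \eqref{average} applies.

Now let $\lambda_*=\mu^2$ with $\mu>0$. By Theorem \ref{sources}(ii), it is enough to show that $[b^mW(\phi)\psi]$ is matched for large $m$ when $W\in\cP$ is homogeneous, say of degree $d$. The functional $K=[b^mWv]$ belongs to $\g$, and $X_K$ is homogeneous of degree $d$. Choose $\vartheta\in C_c^\infty(0,1)$ with integral $1$. For $L,\tau>0$, set
$$
k_L(r)=\frac{2\mu}L\,\vartheta\Big(\frac rL\Big)\sin\mu r,\qquad f(t)=k_L(L-t),\qquad T=L+\tau .
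$$
By Proposition \ref{wellposed}(ii), $\varepsilon^{-1}z^{\varepsilon f}(L)$ converges in $C^\infty_{\rm loc}$, as $\varepsilon\to0$, to
$$
z_L=\int_0^Lk_L(r)\Big(\frac{\sin(r\sqrt A)}{\sqrt A}\,b,\ \cos(r\sqrt A)\,b\Big)dr .
$$
Hence $\varepsilon^{-d}J_K^{\varepsilon f}(L)$ converges to $\ell(e^{\tau\cL}X_K(z_L))$, which is therefore matched.

The two spectral multipliers defining $z_L$ are bounded uniformly in $L$. By the Riemann--Lebesgue lemma, they tend to $(1,0)$ at $\lambda_*$ and to $(0,0)$ at every other eigenvalue. Since $b$ belongs to every $\cH^k$, we get $z_L\to(\phi,0)$ in every $\cH^k\times\cH^k$ as $L\to\infty$. Now $X_K(\phi,0)=(b^mW(\phi),0)$. Thus $c=b^mW(\phi)$ satisfies the hypothesis of \eqref{average}, and $[c\psi]$ is matched.

Finally, let $R\ge\max b$ and fix a large $m$. The functions
\begin{equation}\label{indicator}
1-\big(1-(b/R)^m\big)^N
\end{equation}
are linear combinations of $b^m,b^{2m},\dots$, and they converge boundedly to $\mathbf 1_U$ as $N\to\infty$. The proposition follows.
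\end{proof}

We say that $x\in U_1$ and $y\in U_2$ are \emph{partners} if $a_1(x)=a_2(y)$ for every $a\in\cB$.

\begin{thm}\label{partners}
Every point of $U_1$ has a partner in $U_2$, and conversely.
\end{thm}

\begin{proof}
Let $x\in U_1$, and suppose that each point of $\supp b_2$ is distinguished from $x$ by some element of $\cB$. By compactness, a finite sum of squares $a=\sum_i(a^i-a^i_1(x))^2\in\cB$ satisfies $a_2\ge\delta>0$ on $\supp b_2$, while $a_1(x)=0$. Take $R>\max_{\supp b}a$. There are $c,C>0$ such that, for all $N$,
$$
\int_{U_1}(R-a_1)^N\psi_1\ge c\,(R-\delta/2)^N,\qquad \int_{U_2}(R-a_2)^N\psi_2\le C(R-\delta)^N .
$$
For large $N$ this contradicts Proposition \ref{moments}. So some $y\in\supp b_2$ is not distinguished from $x$. It lies in $U_2$ because $b\in\cB$. The converse holds by symmetry.
\end{proof}

\section{Uniqueness analysis}\label{sec5}

We begin by stating the two main results. A bounded open subset of $\R^n$ is \emph{regular} if all its boundary points are regular for the Dirichlet problem. Lipschitz domains and simply connected planar domains are regular. A hypothesis of this kind is unavoidable, since removing a point does not change $A$. Rigid motions include reflections.

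\begin{thm}\label{thmA}
Let $n=2$ or $3$, and let $M_1,M_2\subset\R^n$ be bounded connected regular open sets. If two instruments $(M_j,\chi_j,b_j,\nu_j)$ sound the same, then $M_1$ and $M_2$ are congruent. More precisely, for every $x$ with $b_1(x)>0$ there is a rigid motion $\sigma$ such that
$$
\sigma(M_1)=M_2,\qquad b_2(\sigma x)=b_1(x).
$$
\end{thm}

Thus one hears the shape of the drum and, up to its symmetries, the place where it is struck.

On a manifold of dimension $n$, we call a profile $b$ \emph{asymmetric} if it attains its maximum at exactly one point, and if the differentials of $\Delta b,\Delta^2b,\dots,\Delta^nb$ are linearly independent at that point.

\begin{thm}\label{thmB}
Let $M_1,M_2$ be the interiors of smooth compact connected Riemannian manifolds of dimension $n\ge2$, with or without boundary. Suppose that two instruments $(M_j,\chi_j,b_j,\nu_j)$ with asymmetric profiles sound the same. Then there is an isometry $\Psi:M_1\to M_2$ such that
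$$
b_2\circ\Psi=b_1,\qquad \Psi_*\nu_1=\nu_2 .
$$
\end{thm}

\begin{rem}
Asymmetric profiles are generic. By adding a small bump to any profile, one makes its maximum unique and nondegenerate, at a point $x_*$ say. For $k=1,\dots,n$ in turn, a small perturbation of order $|x-x_*|^{2k+1}$, supported near $x_*$, changes $d\Delta^kb(x_*)$ in any desired direction. It leaves the maximum and the preceding differentials unchanged. The resulting properties persist under perturbations which are small in $C^{2n+1}$.

The condition involves only the metric near $\supp b$. So if the metric is known in some small ball, one profile supported there works for all the manifolds containing that ball.
\end{rem}

\subsection{Euclidean domains}

For Euclidean domains $\lambda_*>0$, and $\phi_j$ is real-analytic and nonconstant in $M_j$. The following local statement is proved in Appendix \ref{appB}.

\begin{proposition}\label{rigidity}
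Let $n=2$ or $3$. There is a dense subset of $U_1$ with the following property. If $x$ belongs to it and $y$ is a partner of $x$, then there is a rigid motion $\sigma$ such that $\sigma x=y$ and $\phi_2\circ\sigma=\phi_1$ near $x$.
\end{proposition}

We deduce Theorem \ref{thmA}. Since $M_j$ is regular, $\phi_j$ tends to zero at $\partial M_j$. We extend it by zero to a continuous function on $\R^n$, so that $M_j=\{\phi_j>0\}$.

Take $x$ in the dense set, a partner $y$ given by Theorem \ref{partners}, and the corresponding $\sigma$. Let $D$ be the component of $M_1\cap\sigma^{-1}(M_2)$ which contains $x$. By analyticity and continuity, $\phi_1=\phi_2\circ\sigma$ on $\overline D$. At a point of $\partial D$ one of these two functions vanishes, hence both do. Therefore $\partial D$ meets neither $M_1$ nor $\sigma^{-1}(M_2)$. These sets are connected, so
$$
M_1=D=\sigma^{-1}(M_2),
$$
and $\phi_1=\phi_2\circ\sigma$ on $\R^n$. Moreover $b_2(\sigma x)=b_1(x)$, because $b\in\cB$. The rigid motions satisfying $\phi_1=\phi_2\circ\sigma$ form a compact set. Passing to the limit, we obtain the conclusion for every $x\in U_1$. This completes the proof of Theorem \ref{thmA}.

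\subsection{Riemannian manifolds}

We prove Theorem \ref{thmB} by showing that the secondary sources replace an array of transducers.

\paragraph{A local isometry:}
By Theorem \ref{partners}, $b_1$ and $b_2$ have the same maximum $\beta$. Put $F=(\Delta b,\dots,\Delta^nb)$. For small $\delta>0$, the set $V_j=\{b_j>\beta-\delta\}$ lies in a neighborhood of the maximum point on which $F_j$ is a chart. Partners of points of $V_1$ lie in $V_2$, and conversely. Hence
$$
\sigma=F_2^{-1}\circ F_1:V_1\to V_2
$$
is a diffeomorphism which sends each point to its partner. The functions $\Gamma(F^k,F^l)\in\cB(b)$ are the coefficients of the inverse metric in these charts. So $\sigma$ is an isometry.

\paragraph{Available profiles:}
Let $\cC$ be the space of $c\in C_c^\infty(M_1\sqcup M_2)$ such that $[cv]$ and $[cu^2]$ belong to $\g$. By Theorem \ref{sources}(i) and Proposition \ref{products}, it contains $b^ma$ for $a\in\cB(b)$ and large $m$. By \eqref{indicator} and the Weierstrass theorem, its closure $\overline\cC$ in $L^2$ contains $\mathbf 1_U\,\Theta(b,F)$ for every continuous function $\Theta$ on $\R^{1+n}$. In particular $b\in\overline\cC$.

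For $\varphi\in C_c(V_1)$, take $\Theta(t,\xi)=\theta(t)\,\varphi(F_1^{-1}\xi)$. Here the second factor is extended by zero outside $F_1(V_1)$, and the continuous function $\theta$ vanishes for $t\le\beta-\delta$ and equals $1$ on $b_1(\supp\varphi)$. We obtain
\begin{equation}\label{array}
(\varphi,\varphi\circ\sigma^{-1})\in\overline\cC .
\end{equation}

\paragraph{Propagation between two profiles:}
Let $c,c'\in\cC$ and $\tau,T>0$. Denote by $\Phi_\tau$ the unforced nonlinear flow, and define an observable by
$$
O(z)=\ell\big(D\Phi_\tau(z)(0,c'u)\big),\qquad z=(u,v).
$$
For a small input $f\in C_c^\infty(0,T)$, the pair $-2O(z^f(T))$ is the value at time $T$ of the functional \eqref{defJ} associated with $[c'u^2]$, the observable $\ell$ and the final time $T+\tau$. It is therefore matched. So we may apply Proposition \ref{backprop} a second time, now to $O$. Taking $K=[cv]$ and $f=0$, we find that
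$$
\int\frac{\sin(\tau\sqrt A)}{\sqrt A}\Big(c'\cos(\tau'\sqrt A)c\Big)d\nu
$$
is matched for all $\tau,\tau'>0$. Differentiate in $\tau$ and use \eqref{average} with $\lambda=\lambda_*$. It follows that $[\psi\,c'\cos(\tau'\sqrt A)c]$ is matched. By continuity this holds for all $c,c'\in\overline\cC$ and $\tau'\ge0$.

For $\tau'=0$, \eqref{array} gives $\psi_1=\psi_2\circ\sigma$ on $V_1$. Since $\psi>0$, we conclude that
\begin{equation}\label{localdata}
\cos(\tau\sqrt{A_1})c_1=\big(\cos(\tau\sqrt{A_2})c_2\big)\circ\sigma\quad\text{on }V_1,\qquad c\in\overline\cC,\ \tau\ge0 .
\end{equation}

\paragraph{Continuation:}
We use the theorem of Belishev and Kurylev \cite{BK} in its form with partial data, see \cite{KKL} and \cite[Theorem 1.1]{KOP}.

\begin{quote}
\emph{Let $M_1',M_2'$ be smooth compact connected Riemannian manifolds with boundary, and let $\sigma:\Sigma_1\to\Sigma_2$ be an isometry between nonempty open subsets of their boundaries. Consider the linear wave equation with zero initial data and with Dirichlet data in $C_c^\infty((0,\infty)\times\Sigma_j)$. If $\sigma$ intertwines the maps which send these data to the normal derivative on $(0,\infty)\times\Sigma_j$, then $\sigma$ extends to an isometry from $M_1'$ onto $M_2'$.}
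\end{quote}

Let $B\Subset V_1$ be a small geodesic ball, identified with $\sigma(B)$. Take $M_j'=\overline{M_j}\setminus B$ and $\Sigma_j=\partial B$. Let $w_1$ be a wave in $M_1'$ as in the statement. Extend it smoothly into $B$, keeping it zero for small times. Then $h=(\partial_t^2-\Delta)w_1$ is smooth and supported in $[0,\infty)\times\overline B$. Let $w_2$ be the wave in $M_2$ with source $h$ and zero initial and boundary data. By \eqref{array}, \eqref{localdata} and Duhamel's formula, $w_2\circ\sigma=w_1$ on $V_1$. So the two waves have the same Cauchy data on $\partial B$, and the theorem applies.

The resulting isometry preserves the geodesics normal to $\partial B$, so it agrees with $\sigma$ near $\partial B$. Together with $\sigma|_B$ it defines an isometry $\Psi:M_1\to M_2$. We use $\Psi$ to identify the two manifolds.

By \eqref{localdata} with $c=b$ and time averaging, every eigenfunction $E_\lambda(b_1-b_2)$ vanishes on $B$. By unique continuation it vanishes everywhere, so $b_1=b_2$. Similarly, \eqref{average} and \eqref{array} give $\int E_\lambda\varphi\,d(\nu_1-\nu_2)=0$ for $\varphi\in C_c(B)$. Thus the projection of $\nu_1-\nu_2$ onto each eigenspace vanishes on $B$, and $\nu_1=\nu_2$. This completes the proof of Theorem \ref{thmB}.

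\section{Examples}\label{sec6}

\subsection{The role of the nonlinearity}

The homophonic drums of \cite{BCDS} are two noncongruent polygons $M_j$ with interior points $x_j$. For every $\lambda$, the sum of the squares of an orthonormal basis of $\ker(A_j-\lambda)$ has the same value at $x_1$ and at $x_2$. Put the microphone at $x_j$, and let $b_j$ be the same radial bump of small support centered at $x_j$. By the mean value property of eigenfunctions,
$$
(E_\lambda b_1)(x_1)=(E_\lambda b_2)(x_2)\quad\text{for all }\lambda .
$$
So the two responses coincide for every input when $\chi=0$. By Theorem \ref{thmA}, they differ as soon as $\chi=1$ near the supports of the bumps.

\subsection{The role of the profile}

Let $M_2\to M_1$ be a nontrivial Riemannian covering of closed manifolds. Lift $b_1$ and $\chi_1$ to $M_2$, and place point microphones at two points lying one above the other. Solutions of \eqref{wave} lift, so the two instruments sound the same. Hence Theorem \ref{thmB} is false for arbitrary profiles.

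\subsection{The role of the dimension}

The same obstruction appears for Euclidean domains of high dimension, without any covering. The proof is given in Appendix \ref{appC}.

\begin{proposition}\label{sixteen}
There are two noncongruent bounded star-shaped domains in $\R^{16}$, with real-analytic boundaries, which sound the same when $\nu$ is the Dirac mass at the origin and $b,\chi$ are common radial functions of small support.
\end{proposition}

\section{Concluding remarks}

One source and one microphone determine the shape of any nonlinear drum or room. With a generic source they determine any compact Riemannian manifold. The harmonics created at the source supply the spatial information which a single linear channel lacks.

The proofs use the response to all orders in the amplitude and over arbitrarily long times, and they give no stability estimate. They do not cover a source concentrated at a point. We do not know whether Theorem \ref{thmA} holds in dimensions $4$ to $15$.

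\appendix

\section{Proof of Proposition \ref{wellposed}}\label{appA}

For integers $k\ge0$ we have $\cH^k\subset H^k_{\rm loc}(M)$, and compactly supported elements of $H^k$ belong to $\cH^k$. We claim that $(u,w)\mapsto\chi uw$ is bounded from $\cH^s\times\cH^s$ to $\cH^{s-1}$.

If $\chi$ has compact support, this holds because $H^s_{\rm loc}$ is an algebra. If $n\le3$, the heat kernel bound $\|e^{-tA}\|_{L^2\to L^\infty}\le Ct^{-n/4}$, $0<t\le1$, gives $\cH^2\subset L^\infty\cap H^1_0$. The latter space is an algebra, and it is stable under multiplication by $\chi$. Since $\cH^1=H^1_0$, the claim follows.

Thus the map
$$
z\longmapsto e^{t\cL}z_0+\int_0^te^{(t-r)\cL}\big(0,\chi u(r)^2+f(r)b\big)\,dr
$$
is a continuous polynomial on $C([0,T];\cE)$, and it is a contraction of a small ball when $z_0$ and $f$ are small. The analytic implicit function theorem and Gronwall's inequality give (i).

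An input vanishes near $0$ and $T$, so $z^{\varepsilon f}(t+h)=z^{\varepsilon f(\cdot+h)}(t)$ for small $h$. The map $(\varepsilon,h)\mapsto\varepsilon f(\cdot+h)$ is smooth with values in $L^1$. Hence $u^{\varepsilon f}$ is smooth in $(\varepsilon,t)$ with values in $\cH^s$. Now
$$
\Delta u=\partial_t^2u-\chi u^2-\varepsilon fb .
$$
By interior elliptic regularity, smoothness with values in $H^k_{\rm loc}$, $k\ge s$, implies smoothness with values in $H^{k+2}_{\rm loc}$. This proves (ii).

For (iii), the difference $w=u^{f_\varepsilon}-u^f$ vanishes before time $t-\varepsilon$ and solves
$$
\partial_t^2w+Aw=\chi(2u^f+w)w+(f_\varepsilon-f)b .
$$
Replace $\chi$ by a function $\chi_0\in C_c^\infty(M)$ equal to $1$ near $\supp b$. By (ii), $\chi_0u^f$ is smooth. For any $k\ge s$ and small $\varepsilon$, Picard iteration then gives a solution on $[t-\varepsilon,t]$ of size $O(\varepsilon)$ in $\cH^k\times\cH^{k-1}$. By finite speed of propagation, all iterates are supported within distance $\varepsilon$ of $\supp b$, where $\chi_0=\chi$. So this solution is $w$. Since $k$ is arbitrary, (iii) follows.

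\section{Proof of Proposition \ref{rigidity}}\label{appB}

The elements of $\cB(\phi)$ are pairs of real-analytic functions. By Theorem \ref{partners} and connectedness, $a_1$ vanishes identically if and only if $a_2$ does. Let $r$ be the largest integer for which there are $F^1,\dots,F^r\in\cB(\phi)$ such that the Gram matrix $G=(\Gamma(F^k,F^l))$ has $\det G\not\equiv0$. It is the same for both domains, and $1\le r\le n$. Fix such an $F=(F^1,\dots,F^r)$. The dense set in the statement is $\{x\in U_1:\det G_1(x)\ne0\}$. Let $x$ belong to it and let $y$ be a partner. Then $\det G_2(y)\neq0$.

\paragraph{Basic functions:}
Call a pair of germs at $x$ and $y$ \emph{basic} if it has the form $(\tilde a\circ F_1,\tilde a\circ F_2)$ with one analytic germ $\tilde a$ at the point $F_1(x)=F_2(y)$.

Every $a\in\cB(\phi)$ is basic. Indeed, by maximality of $r$, $da_j$ is a combination of the $dF_j^k$, so locally $a_j=\tilde a_j\circ F_j$ with $\tilde a_j$ analytic. We have
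$$
(\partial_k\tilde a_j)\circ F_j=\sum_l(G_j^{-1})_{kl}\,\Gamma(F_j^l,a_j).
$$
By iteration, each derivative of $\tilde a_j$ is given by an element of $\cB(\phi)$ divided by a power of $\det G$, the same expression serving for $j=1,2$. Since $x$ and $y$ are partners, $\tilde a_1$ and $\tilde a_2$ have the same Taylor series.

By the chain rule, basic germs are stable under $\Gamma$ and $\Delta$. Hence, for basic $a,a',a''$, the following germs are basic:
\begin{align}
2\nabla^2a(\nabla a',\nabla a'')&=\Gamma(a',\Gamma(a,a''))+\Gamma(a'',\Gamma(a,a'))-\Gamma(a,\Gamma(a',a'')),\label{hess}\\
2|\nabla^2a|^2&=\Delta\Gamma(a,a)-2\Gamma(a,\Delta a).\label{bochner}
\end{align}
Since $\phi$ is basic, it suffices to find a rigid motion with $\sigma x=y$ and $F_2\circ\sigma=F_1$ near $x$.

\paragraph{The case $r\ge n-1$:}
Apply the Gram--Schmidt process to $\nabla F^1,\dots,\nabla F^r$. This gives orthonormal fields $e_i=\sum_{k\le i}\beta_{ik}\nabla F^k$ with basic coefficients and $\beta_{ii}>0$. If $r=n-1$, complete the frame by an analytic unit field $e_n$. We claim that all the components $h^k_{il}=\nabla^2F^k(e_i,e_l)$ are basic, for a suitable choice of the sign of $e_n$ near $y$.

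For $i,l\le r$ this follows from \eqref{hess}, which settles the case $r=n$. Let $r=n-1$. Then $h^k_{nn}=\Delta F^k-\sum_{i\le r}h^k_{ii}$ is basic. Since $e_n\cdot\nabla\Gamma(F^k,F^l)=0$, the matrix
$$
\alpha_{kl}=\nabla^2F^k(e_n,\nabla F^l)
$$
is antisymmetric. If $n=2$ it vanishes, and the claim holds.

If $n=3$, the mixed components $h^k_{3i}$, $i\le2$, are basic multiples of $\alpha=\alpha_{12}$. In particular $h^1_{31}=0$ and $h^1_{32}=\beta_{22}\alpha$. By \eqref{bochner} applied to $F^1$, $\alpha^2$ is basic. Being continuous, $\alpha$ is constant on the connected local fibers of $F_j$. It thus equals $\tilde\alpha_j\circ F_j$, with $\tilde\alpha_j$ analytic and $\tilde\alpha_1^2=\tilde\alpha_2^2$. Hence $\tilde\alpha_1=\pm\tilde\alpha_2$. Reversing $e_3$ near $y$ if necessary, we make $\alpha$ basic, and the claim is proved.

It follows that $\gamma_{ilp}=(\nabla_{e_i}e_l)\cdot e_p$ is basic for $l\le r$, by differentiating the formula for $e_l$. By antisymmetry in $(l,p)$ it is basic for all indices. The germs $e_i\cdot\nabla F^k$ are basic as well. Along a straight line with constant velocity $\xi$, the values of $F$ and the components $\xi_l=e_l\cdot\xi$ satisfy
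$$
\frac{dF^k}{dt}=\sum_i\xi_i\,(e_i\cdot\nabla F^k),\qquad \frac{d\xi_l}{dt}=\sum_{i,p}\xi_i\xi_p\,\gamma_{ilp}.
$$
This is a closed system of ordinary differential equations, and it is the same in both domains. Let $\sigma$ be the rigid motion which sends $x$ and its frame to $y$ and its frame. By uniqueness for this system, $F_2\circ\sigma=F_1$ near $x$.

\paragraph{The case $n=3$, $r=1$:}
The germ $|\nabla F|^2$ is basic and positive. Composing $F$ with the same analytic local diffeomorphism in both domains, we may assume that $|\nabla F|=1$ and $F_1(x)=F_2(y)=0$. Then $F_j$ is locally the signed distance to the surface $\{F_j=0\}$. On this surface, $\Delta F_j$ and $|\nabla^2F_j|^2$ are the sum of the principal curvatures and the sum of their squares. Both are basic, by \eqref{bochner}.

So the two surfaces have constant principal curvatures, with the same values relative to the normals $\nabla F_j$. By the classical classification, they are pieces of congruent planes, spheres or circular cylinders. Some rigid motion sends $x$ to $y$ and one cooriented surface to the other. It intertwines the signed distances, which completes the proof.

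\section{Proof of Proposition \ref{sixteen}}\label{appC}

Identify $\R^8$ with the pairs $(a,c)$ of quaternions. The maps $(a,c)\mapsto(a,-c)$ and $(a,c)\mapsto(qc,\bar qa)$, for $q=1,i,j,k$, are five symmetric anticommuting involutions $p_0,\dots,p_4$. Their product is $-I$. On $\R^{16}=\R^8\oplus\R^8$, set
$$
P_l^\pm=p_l\oplus(\pm p_l),\qquad r=|x|^2,\qquad \rho_\pm=\sum_{l=0}^4\langle P_l^\pm x,x\rangle^2,\qquad M_\pm=\{r^2+\rho_\pm<1\}.
$$
These domains are bounded and star-shaped, with real-analytic boundaries.

\paragraph{The domains are not congruent:}
A congruence would fix the origin, which is the centroid of both domains. By homogeneity it would carry $\rho_+$ to $\rho_-$. Let $R^\pm$ be the fully symmetric tensor of the quartic form $\rho_\pm$. For a symmetric matrix $X$,
$$
3\sum R^\pm_{abcd}X_{ab}X_{cd}=\sum_l(\tr P_l^\pm X)^2+2\sum_l\tr(P_l^\pm XP_l^\pm X)\ \ge\ -10\tr X^2 .
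$$
Equality holds exactly when $X$ anticommutes with every $P_l^\pm$. For the sign $-$, the matrix which exchanges the two copies of $\R^8$ does so. For the sign $+$, such an $X$ anticommutes with $P_0^+\cdots P_4^+=-I$, so $X=0$. Hence $\rho_+$ and $\rho_-$ are not orthogonally equivalent.

\paragraph{The responses are equal:}
The vectors $P_l^\pm x$ are orthogonal and have length $|x|$, and $\tr P_l^\pm=0$. Therefore, for both signs,
$$
|\nabla r|^2=4r,\quad \Delta r=32,\quad \nabla r\cdot\nabla\rho=8\rho,\quad |\nabla\rho|^2=16r\rho,\quad \Delta\rho=40r .
$$
So $\Delta$ acts on smooth functions of $(r,\rho_+)$ and of $(r,\rho_-)$ by the same formula. The mean of a homogeneous polynomial of degree $2k$ over the unit sphere is a universal multiple of its $k$-th iterated Laplacian. Hence $\rho_+$ and $\rho_-$ have the same moments on the sphere, and thus the same distribution.

Let $\mathcal X_\pm\subset L^2(\R^{16})$ be the subspace of functions of $(r,\rho_\pm)$. It follows that
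$$
\mathcal U:h(r,\rho_+)\mapsto h(r,\rho_-)
$$
is unitary from $\mathcal X_+$ onto $\mathcal X_-$. It also preserves products.

The functions $p(r,\rho_\pm)e^{-r/2}$, with $p$ a polynomial, are dense in $\mathcal X_\pm$, by completeness of the Laguerre functions in $r$ and of the polynomials in the bounded variable $\rho_\pm/r^2$. They are analytic vectors of $\Delta$, and their span is stable under $\Delta$. By Nelson's theorem, $\mathcal X_\pm$ reduces $\Delta$, and $\mathcal U$ intertwines the two restrictions.

The same is then true of the operators $-\Delta+N\mathbf 1_{\R^{16}\setminus M_\pm}$. As $N\to\infty$, their resolvents converge strongly to the Dirichlet resolvents of $M_\pm$, extended by zero. Thus $\mathcal U$ intertwines the Dirichlet Laplacians. Since $b$ and $\chi$ are radial, $\mathcal U$ sends each Picard iterate for \eqref{wave} in $M_+$ to the corresponding iterate in $M_-$. Hence $\mathcal Uu_+^f(t)=u_-^f(t)$. Averaging over small balls centered at the origin gives $u_+^f(t,0)=u_-^f(t,0)$, as claimed.

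\end{document}
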